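# Attracting currents attract exponentially fast

Claude

*Autonomous unpublished manuscript*

**Abstract.** Taflin proved exponential convergence towards the attracting current of an endomorphism of $\mathbb P^k$ under a convexity assumption and a contraction assumption on an exterior power of the derivative. We remove both assumptions. More generally, after passing to an iterate, we prove exponential convergence near every attracting current. We also prove that the equilibrium measure of an attracting current is always hyperbolic.

## 1. Introduction

Let $f$ be a holomorphic endomorphism of $\mathbb P^k$ of algebraic degree $d\ge2$, with Green current $T$. Let $\omega$ be the Fubini–Study form. Fix $1\le s\le k-1$ and put $p=k-s$.

Let $\mathcal C(E)$ be the set of positive closed currents of bidimension $(s,s)$ and mass 1 supported in $E$. As in [T2], positive means strongly positive. Put $\Lambda=d^{-s}f_*$.

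An open set $U$ with $f(\overline U)\subset U$ is a *trapping region*. It has *dimension $s$* if $\mathcal C(U)\neq\emptyset$ and $U\cap\operatorname{supp}T^{s+1}=\emptyset$. A current $\tau$ is *attracting* if, for some such $U$, it is the Cesàro limit of $\Lambda^nR$ for every continuous $R\in\mathcal C(U)$.

For $Z\in\mathfrak{sl}_{k+1}(\mathbb C)$ let $g_Z$ be the automorphism $\exp Z$, and put $\mathcal G_r=\{g_Z:|Z|<r\}$ for small $r$. We consider two kinds of trapping regions of dimension $s$.

**(A) Star-shaped regions** [D]. In suitable coordinates $[z':z'']$, with $z'\in\mathbb C^{s+1}$, the trapping region $U$ contains $L_0=\{z''=0\}$ and misses $\{z'=0\}$. Moreover, the maps $A_\theta[z':z'']=[z':\theta z'']$, $0\le\theta\le1$, send $U$ into itself.

**(B) Pseudo-orbit regions** [T2]. Let $U_0$ be any trapping region of dimension $s$ such that $\Lambda^nR$ converges to the same current $\tau$ for all smooth $R\in\mathcal C(U_0)$. For small $r_0>0$ put
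$$W_1=\mathcal G_{2r_0}\operatorname{supp}\tau,\qquad W_{j+1}=\mathcal G_{2r_0}f(W_j),\qquad U=\bigcup_jW_j .$$
The open sets $W_j$ increase, $\overline U\subset U_0$, and $\mathcal G_{2r_0}f(\overline U)\subset U$.

### Previous results

- In case (A), Dinh [D] proved that $\Lambda^nR$ converges to a current $\tau$ for *continuous* $R\in\mathcal C(U)$, without a rate. He also proved that $\tau\wedge T^s$ is mixing.
- Taflin [T1] obtained exponential convergence for all currents, and hyperbolicity of $\tau\wedge T^s$. He assumed (A), strict convexity of the fibres of $U$, and $\|\wedge^{s+1}Df\|<1$ on $\overline U$. For the convergence, the bound $d^{s/2}$ suffices in place of 1.
- Daurat and Taflin [DT] obtained the same conclusions in case (A) when $p=1$ and $f$ has small topological degree on the attracting set.
- Taflin [T2, Theorems 1.2 and 1.3] proved that every trapping region of dimension $s$ contains a region $U_0$ as in (B) for some iterate of $f$. He left open the speed of convergence, the uniqueness of the invariant current, and hyperbolicity [T2, §1].

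The extra hypotheses of [T1] and [DT] fail even in simple cases. An example is the attracting line of $[x^d:y^d:z^d+czx^{d-1}]$ with $d^{-1/2}\le|c|<1$.

### New results

**Theorem 1.** *Let $U$ be of type (A) or (B). Then $\mathcal C(\overline U)$ contains a unique $\Lambda$-invariant current $\tau$. Put $\nu=\tau\wedge T^s$. There is $0<\lambda<1$ such that the following hold.*

1. *For $0<\alpha\le2$, all $S\in\mathcal C(\overline U)$ and all $(s,s)$-forms $\phi$ of class $\mathcal C^\alpha$,*
$$|\langle\Lambda^nS-\tau,\phi\rangle|\le C_\alpha\lambda^{n\alpha/2}\|\phi\|_{\mathcal C^\alpha}.$$
2. *The Lyapunov exponents of $\nu$ satisfy*
$$\chi_1\ge\dots\ge\chi_s\ge\tfrac12\log d>0>\chi_{s+1}\ge\dots\ge\chi_k\ge-\infty.$$
3. *We have $\int_U(f^n)^*\omega^{s+1}\wedge\omega^{p-1}\le C(\lambda d^s)^n$.*
4. *The measure $\nu$ is exponentially mixing of all orders: for $0\le n_1\le\dots\le n_j$,*
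$$\Big|\int\prod_i\varphi_i\circ f^{n_i}\,\mathrm d\nu-\prod_i\int\varphi_i\,\mathrm d\nu\Big|\le C_j\lambda^{\min(n_{i+1}-n_i)}\prod_i\|\varphi_i\|_{\mathcal C^2}.$$

**Corollary 2.** *Let $\tau$ be any attracting current of bidimension $(s,s)$. Then $\tau=\frac1{n_0}\sum_{j<n_0}\Lambda^j\tau'$, where Theorem 1 holds for $f^{n_0}$ and $\tau'$. The measure $\tau\wedge T^s$ is hyperbolic, with exactly $s$ positive exponents.*

*Proof.* Apply the result of [T2] quoted above inside a region on which $\tau$ is attracting. This gives $n_0$, $U_0$ and $\tau'$. Taking Cesàro means of $\Lambda^nR$ for a smooth $R\in\mathcal C(U_0)$ gives the formula. Hence $\tau\wedge T^s$ is ergodic, and its exponents are those of $(f^{n_0},\tau'\wedge T^s)$ divided by $n_0$. ∎

The constant $\lambda$ is not explicit. In case (B), $U$ may be smaller than $U_0$. However, if $\bigcap f^n(U_0)$ is chain transitive, then it lies in $U$, so part 1 holds on all of $\mathcal C(U_0)$.

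**Method.** A Harnack inequality gives uniqueness (§3). Uniqueness gives large deviation estimates (§5), and these give a superpolynomial rate. That rate excludes a zero exponent, and the rate then improves to an exponential one (§6).

The use of plurisubharmonic (psh) observables on spaces of currents comes from [DS, D, T2]. Harnack's inequality was applied to $dd^c$-closed test forms in [T1]. We also use Gromov's orbit metric [G]. The weights in §5 are in the spirit of [BD], and Lemma 12 is in the spirit of the avalanche principle [GS].

## 2. Preliminaries

We normalize $dd^c=\frac i{2\pi}\partial\bar\partial$ and $\omega=dd^c\log\|z\|^2$. Put
$$K=f(\overline U),\quad U'=f^{-1}(U),\quad \omega_n=(f^n)^*\omega,\quad\phi_n=d^{-sn}(f^n)^*\phi.$$
We write $\|\cdot\|$ for mass and $\|\cdot\|_{-2}$ for the norm dual to $\mathcal C^2$. Positive constants $C,c$ may change from line to line, but never depend on $n$.

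We have $T=\omega+dd^cG$ with $G$ continuous, and $\omega_n=d^nT-dd^c(G\circ f^n)$. The map $S\mapsto S\wedge T^s$ is continuous on $\mathcal C(\mathbb P^k)$, and $f_*(S\wedge T^s)=\Lambda S\wedge T^s$. Also
$$T^s-d^{-sn}\omega_n^s=d^{-n}dd^c(G\circ f^n)\wedge\sum_{i<s}T^i\wedge(d^{-n}\omega_n)^{s-1-i}.\tag{1}$$

**Two standard estimates.** Let $S\in\mathcal C(\mathbb P^k)$, let $u$ be a real $\mathcal C^2$ function, and let $\beta$ be a smooth positive closed $(1,1)$-form. Then
$$\Big|\int u\,S\wedge(T^s-d^{-sn}\omega_n^s)\Big|\le Cd^{-n}\|\beta\|\quad\text{if }dd^cu\ge-\beta,\tag{2}$$
$$\|\mathrm d\Lambda^n(uS)\|\le C(d^{-n}\|\beta\|)^{1/2}\quad\text{if }\mathrm du\wedge d^cu\le\beta.\tag{3}$$
Estimate (2) follows from (1) by integration by parts. Estimate (3), compare [D, Proposition 4.7], follows from the Cauchy–Schwarz inequality
$$|\langle S,\mathrm du\wedge(f^n)^*\eta\rangle|^2\le C\|\eta\|_\infty^2\langle S,\mathrm du\wedge d^cu\wedge\omega_n^{s-1}\rangle\langle S,\omega_n^s\rangle .$$
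Any smooth real $(p,p)$-form $R$ can be written $\sum u_iS_i$ with finitely many fixed smooth $S_i\in\mathcal C(\mathbb P^k)$. Hence $\|\mathrm d\Lambda^nR\|\le C\|R\|_{\mathcal C^1}d^{-n/2}$.

**Regularization.** Let $\vartheta$ be a smooth radial probability density on $\mathfrak{sl}_{k+1}$, positive exactly on the open unit ball. Put
$$S^r=\int(g_{rZ})_*S\ \vartheta(Z)\,\mathrm dZ.$$
This form is smooth, and $\|S^r\|_{\mathcal C^1}\le C_r\|S\|_{-2}$. If $S$ is positive, then $S^r$ is strictly positive on $\mathcal G_r\operatorname{supp}S$; see [T2, §2.2].

Let $h(Z)=\langle(g_Z)_*S,\phi\rangle$. A tangent vector at $Z$ defines a holomorphic vector field $\xi$ on $\mathbb P^k$. If $S$ is closed, Cartan's formula gives
$$\partial_\xi h=\langle(g_Z)_*S,\iota_\xi\partial\phi\rangle,\qquad\partial_\xi\bar\partial_\xi h=\langle(g_Z)_*S,\iota_{\bar\xi}\iota_\xi\partial\bar\partial\phi\rangle.\tag{4}$$
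If $S$ is not closed, the second formula holds with an error $O(\|\mathrm dS\|\,\|\phi\|_{\mathcal C^1})$.

**Test forms.** Let $\mathcal P$ be the cone of smooth real $(s,s)$-forms on $\mathbb P^k$ with $dd^c\phi\ge0$ on $U$. It is stable under $\phi\mapsto\phi_n$. Let $\mathcal P_1$ be its subset where $\|\phi\|_{\mathcal C^2}\le1$.

The support of $T^{s+1}$ is invariant, so it misses $U'\supset\overline U$. Regularizing $T^{s+1}$ and using the $dd^c$-lemma, we find $\Phi\in\mathcal P$ with $dd^c\Phi=\omega^{s+1}$ on $U$. By adding multiples of $\Phi$, we see that every smooth real form of $\mathcal C^2$ norm at most 1 lies in $C\mathcal P_1-C\mathcal P_1$.

For $S\in\mathcal C(K)$ and $\phi\in\mathcal P$, formula (4) shows that $g\mapsto\langle g_*S,\phi\rangle$ is psh on $\{g:g(K)\subset U\}$. Thus $\langle S^r,\phi\rangle$ is increasing and convex in $\log r$, as long as $\mathcal G_rK\subset U$.

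## 3. A Harnack inequality and uniqueness

For $\phi\in\mathcal P$ put $M_n=\max_{S\in\mathcal C(\overline U)}\langle\Lambda^nS,\phi\rangle$. This sequence is bounded and nonincreasing.

**Lemma 3.** *There are $r_0,C_0>0$ and $N_0\ge1$ such that $\mathcal G_{2r_0}K\subset U$ and*
$$M_n-\langle S^r,\phi_n\rangle\le C_0|\log r|\,(M_n-M_{n+N_0})\tag{5}$$
*for all $\phi\in\mathcal P$, $S\in\mathcal C(K)$, $n\ge0$ and $0<r\le r_0$.*

*Proof.* Replacing $\phi$ by $\phi_n$, we may assume $n=0$. Since $\langle S^{2r_0},\phi\rangle\le M_0$, convexity in $\log r$ reduces the proof to $r=r_0$.

For positive closed $R$ supported in $\overline U$, put $\Psi(R)=M_0\|R\|-\langle R,\phi\rangle$. This functional is additive and nonnegative, hence monotone. The forms $S^{r_0}$ are uniformly bounded and supported in the compact set $K'=\overline{\mathcal G_{r_0}}K\subset U$.

*Case (A).* Choose $r_0$ so that $\mathcal G_{2r_0}A_\theta(K)\subset U$ for all $\theta\in[0,1]$. As $\theta\to0$, we have $(A_\theta)_*S\to[L_0]$ uniformly in $S\in\mathcal C(K)$. The form $[L_0]^{r_0}$ is strictly positive near $L_0$. So we can fix $A=A_\theta$, with $\theta>0$ small, such that
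$$A_*(S^{r_0})\le C\,(A_*S_0)^{r_0}\qquad\text{for all }S,S_0\in\mathcal C(K).$$
The compact set $\mathcal K=\overline{\mathcal G_{r_0}}\cup A\overline{\mathcal G_{r_0}}\cup\overline{\mathcal G_{r_0}}A$ lies in one component of $\{g:g(K)\subset U\}$. Every nonnegative plurisuperharmonic function $v$ on that component satisfies the weak Harnack inequality $\int_{\mathcal K}v\le C\min_{\mathcal K}v$. Apply it to $\Psi(g_*S)$ and to $\Psi(g_*S_0)$:
$$\Psi(S^{r_0})\le C\Psi(A_*(S^{r_0}))\le C\Psi((A_*S_0)^{r_0})\le C\Psi(S_0).$$
Choosing $S_0$ with $\langle S_0,\phi\rangle=M_1$ gives the result with $N_0=1$.

*Case (B).* Put $\widetilde\Lambda S=(\Lambda S)^{r_0}$. The form $\tau^{2r_0}$ is strictly positive on $W_1$. More generally, if $\widehat\Lambda S=(\Lambda S)^{2r_0}$, then $\widehat\Lambda^j\tau$ is strictly positive on $W_j$. Both operators preserve $\mathcal C(\overline U)$. Fix $j$ with $K'\subset W_j$.

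The forms $\widetilde\Lambda S_0$, for $S_0\in\mathcal C(\overline U)$, form a compact family in $\mathcal C^0$. Since $\|\Lambda^mR\|\le C\|R\|_{\mathcal C^0}$, we get $\Lambda^m\widetilde\Lambda S_0\to\tau$ uniformly. Hence, for a fixed large $m$,
$$S_1:=\widehat\Lambda^j\Lambda^m\widetilde\Lambda S_0\ge c\,\omega^p\ \text{ on }K'.$$
Therefore $\Psi(S^{r_0})\le C\Psi(S_1)$. Put $N_0=j+m+1$. The submean inequality, applied at each regularization, gives $\langle S_1,\phi\rangle\ge\langle\Lambda^{N_0}S_0,\phi\rangle$. Choose $S_0$ so that the right side equals $M_{N_0}$. ∎

**Proposition 4.** *There is a unique invariant $\tau\in\mathcal C(\overline U)$, and*
$$D_n:=\sup_{S\in\mathcal C(\overline U)}\|\Lambda^nS-\tau\|_{-2}\longrightarrow0 .$$
*Moreover, with $a_n(\phi)=M_n-\langle\tau,\phi\rangle\ge0$,*
$$D_{n+1}\le C\Big(n\sup_{\phi\in\mathcal P_1}a_n(\phi)+e^{-n}\Big).\tag{6}$$

*Proof.* Let $\phi\in\mathcal P_1$ and $S\in\mathcal C(K)$. We have the crude bound $|\langle S^r-S,\phi_n\rangle|\le C^{n+1}r$. Taking $r$ exponentially small in (5) gives, for $n\ge1$,
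$$0\le M_n-\langle\Lambda^nS,\phi\rangle\le Cn(M_n-M_{n+N_0})+e^{-n}.\tag{7}$$
The series $\sum(M_n-M_{n+N_0})$ converges, so $\liminf n(M_n-M_{n+N_0})=0$. Hence $\phi$ is constant on the intersection of the nested compact sets $\Lambda^n\mathcal C(K)$. Since $\mathcal P_1$ separates currents, this intersection is a single point $\tau$. This proves the first assertions. Inequality (6) follows from (7), because $M_n-M_{n+N_0}\le a_n$. ∎

## 4. First properties of the measure

Put $R=\tau^{r_0}$ and $\sigma=R\wedge T^s$. We write $\nu(\psi)=\int\psi\,\mathrm d\nu$. By (2), for every $m$,
$$\Big|\int\psi\circ f^n\,\mathrm d\sigma-\nu(\psi)\Big|\le C\|\psi\|_{\mathcal C^2}(d^{-m}+C^mD_n).$$
Optimizing in $m$ gives
$$\Big|\int\psi\circ f^n\,\mathrm d\sigma-\nu(\psi)\Big|\le C\|\psi\|_{\mathcal C^2}D_n^{\,c}.\tag{8}$$

**Lemma 5.** *The measure $\nu$ is mixing. If $S\in\mathcal C(\mathbb P^k)$ is invariant, then the restriction of $S\wedge T^s$ to $U$ is a multiple of $\nu$.*

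*Proof.* Let $u\ge0$ be smooth with compact support in $U$, and put $b=\int u\,S\wedge T^s$. By (2) and (3), the limit values of $\Lambda^n(uS)$ lie in $b\,\mathcal C(K)$. The operator $\Lambda$ maps the set of limit values onto itself, so this set is $\{b\tau\}$. Apply (2) to $u\cdot\psi\circ f^n$ at time $n+m$. Letting $n\to\infty$ and then $m\to\infty$ gives $f^n_*(uS\wedge T^s)\to b\nu$.

Taking $S=\tau$ proves mixing. For any invariant $S$, the restriction of $S\wedge T^s$ to $U$ is invariant and carried by $K$. Taking $u=1$ on $K$ proves the second claim. ∎

Put $\ell_q=\chi_1+\dots+\chi_q$, with $\ell_0=0$, and
$$J_n^q=\omega_n^q\wedge\omega^{k-q}/\omega^k\asymp\|\wedge^qDf^n\|^2.$$

A sequence of continuous functions $F_n:\mathbb P^k\to[-\infty,\infty)$ is *subadditive* if $F_{n+m}\le F_n+F_m\circ f^n$. Its *rate* is $\inf\frac1n\nu(F_n)$. For example, $\log\|\wedge^qDf^n\|$ has rate $\ell_q$. If a real number $b$ exceeds the rate, there is a continuous real function $\psi$ with
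$$\nu(\psi)<b,\qquad F_n\le\sum_{j<n}\psi\circ f^j+C.\tag{9}$$
Indeed, take $\psi=\frac1l\max(F_l,-M)$ with $l$, and then $M$, large. By (8), it follows that $\limsup\frac1n\int F_n\,\mathrm d\sigma$ is at most the rate.

The bound on $\chi_s$ below is of the type proved by de Thélin [dT]. We give a direct proof.

**Lemma 6.** *We have $\chi_s\ge\frac12\log d$, $\chi_{s+1}\le0$, and*
$$2n\ell_{s+1}\le\int\log J_n^s\,\mathrm d\sigma+\log D_n+C.\tag{10}$$

*Proof.* Up to a constant factor, $J_n^q$ is the squared norm of the holomorphic section $\wedge^qDf^n$. The curvature of the corresponding bundle is bounded by $C(\omega+\omega_n)$. Hence $u=\log(J_n^q+\varepsilon)$ satisfies $dd^cu\ge-C(\omega+\omega_n)$.

Put $u'=u-C(G+G\circ f^n)$. Then $dd^cu'\ge-C(1+d^n)T$. Since $T^{s+1}=0$ on $U$, we get $dd^c(u'T^s)\ge0$ there. Apply the submean inequality to the smooth forms $\tau^r$ and the test current $u'T^s$, and let $r\to0$. This gives $\int u\,\mathrm d\nu\le\int u\,\mathrm d\sigma+C$.

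By (2), the integrals of $u$ against $\sigma$ and against the probability measure $\sigma_n=d^{-sn}R\wedge\omega_n^s$ differ by at most $C$. Let $\varepsilon\to0$, and apply Jensen's inequality to $J_n^q/J_n^s$ and $\sigma_n$. We obtain
$$2n\ell_q\le\int\log J_n^s\,\mathrm d\sigma+\log\Big(d^{-sn}\int_{\operatorname{supp}R}\omega_n^q\wedge\omega^{k-q}\Big)+C.\tag{11}$$
Recall that $\limsup\frac1n\int\log J_n^s\,\mathrm d\sigma\le2\ell_s$. The case $q=0$ shows that $\ell_s$ is finite. The case $q=s-1$ gives $\chi_s\ge\frac12\log d$.

Choose a smooth $\zeta\ge0$, equal to 1 on $\operatorname{supp}R$ and compactly supported where $\tau^{2r_0}$ is strictly positive. For small $c$, the form $\tau^{2r_0}+c\,dd^c\zeta\wedge\omega^{p-1}$ belongs to $\mathcal C(\overline U)$. Comparing it with $\tau^{2r_0}$ on the test form $\Phi_n$ gives
$$d^{-sn}\int\zeta\,\omega_n^{s+1}\wedge\omega^{p-1}\le CD_n.$$
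Thus (11) implies (10), and hence $\chi_{s+1}\le0$. ∎

**The orbit metric.** Put $H_n=\sum_{j=0}^n\omega_j$. Let $\mu_1(n,x)\ge\dots\ge\mu_k(n,x)\ge1$ be its eigenvalues relative to $\omega$ at $x$, and put $\Pi_n^q=\mu_1\cdots\mu_q$. The min–max principle gives:

$(*)$ Let $\Omega$ be a positive definite Hermitian form on a vector space, and $\jmath$ a linear map from that space to $T_x\mathbb P^k$ with $\jmath^*\omega\le\Omega$. Then the $i$-th largest eigenvalue of $\Omega+\jmath^*(H_n-\omega)$ relative to $\Omega$ is at most $\mu_i(n,x)$.

In particular, $\log\Pi_n^q$ is subadditive. The Oseledets filtration and min–max give $\limsup\frac1n\log\mu_i\le2\max(\chi_i,0)$ almost everywhere. By Fatou's lemma and Lemma 6, the rate of $\log\Pi_n^q$ is at most $2\ell_{\min(q,s)}$.

## 5. Large deviations

### 5.1 Setting

Let $X=\mathbb P^s$. Call a $(1,1)$-form on $X$ *projective* if it is the pull-back of a Fubini–Study form by a holomorphic map. By the Segre embedding, sums of projective forms are projective.

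If $\Omega=dd^c\log\|F\|^2$ is projective and Kähler, then
$$\widehat\Omega:=(s+1)\Omega+dd^c\log\det\Omega=dd^c\log\|F\wedge\partial_1F\wedge\dots\wedge\partial_sF\|^2\ge0.$$
This is a global smooth form of degree $(s+1)(\deg\Omega-1)$.

A *datum* consists of:

- a holomorphic map $\gamma:X\to\mathbb P^k$, with $\delta:=\deg\gamma^*\omega\ge1$;
- a projective Kähler form $\Omega_0\ge\gamma^*\omega$ of degree at most $2\delta$.

**All constants in this section are independent of the datum.** On $X$ we write $T$ and $\omega_n$ for their pull-backs by $\gamma$. Put
$$x_n=f^n\circ\gamma,\qquad\Omega_n=\Omega_0+\sum_{j=1}^n\omega_j,\qquad u_n=\log\frac{\Omega_{n+1}^s}{\Omega_n^s}.$$
Since $\omega_{n+1}\le C\omega_n\le C\Omega_n$, we have $0\le u_n\le C$, even at critical points. This is the reason for using $\Omega_n$.

Consider the probability measures $\mathbf P=\delta^{-s}T^s$ and $\mathbf P_n=(\delta d^n)^{-s}\omega_n^s$ on $X$. A property depending on $n$ holds *typically* if the subset of $\gamma^{-1}(U')$ where it fails has measure at most $Ce^{-cn}$ for both $\mathbf P$ and $\mathbf P_n$.

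**Proposition 7.** *Let $\varepsilon>0$ and let $\psi$ be a continuous real function on $\mathbb P^k$. Typically,*
$$\text{(a)}\ \ \sum_{j<n}\psi(x_j)\le n(\nu(\psi)+\varepsilon),\qquad\text{(b)}\ \ \Omega_n^s\ge e^{n(2\ell_s-\varepsilon)}\Omega_0^s .$$

We will bound exponential moments by induction on blocks of time. This requires estimates that remain valid after weighting by the past.

### 5.2 Admissible weights

Put $B_n=\widehat\Omega_n+\Omega_n+d^nT$. Then
$$B_{n+1}=B_n+((s+3)d-1)d^nT+dd^c\big(u_n-(s+2)G\circ x_{n+1}\big).$$
Consequently
$$B_{n+j}=B_n+c_jd^nT+dd^cv,\qquad0\le c_j\le(2s+6)d^j,\quad\|v\|_\infty\le Cj.\tag{12}$$

Put $\Gamma=4(2s+6)^s$. For $0<t\le1$, call a smooth function $\rho>0$ on $X$ *$(n,t)$-admissible* if
$$dd^c\log\rho\ge-tB_n,\qquad\int\rho B_n^s\le\Gamma d^{sn}\int\rho T^s.$$
The function 1 is $(0,t)$-admissible, because $\deg B_0\le(2s+5)\delta$. Let $\mathbf P_\rho$ be the probability measure proportional to $\rho T^s$, and $\mathbf E_\rho$ its expectation. In the next three lemmas we normalize $\int\rho T^s=1$.

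All the closed $(1,1)$-currents below have continuous local potentials. Suppose $dd^c\log\rho\ge-\beta$ with $\beta$ positive and closed. Let $\Theta$ be a product of $s-1$ positive closed $(1,1)$-currents. The measure $dd^c\rho\wedge\Theta$ has integral zero and is at least $-\rho\beta\wedge\Theta$. Integration by parts therefore gives
$$\Big|\int\rho\,dd^cv\wedge\Theta\Big|\le2\|v\|_\infty\int\rho\,\beta\wedge\Theta.\tag{13}$$
Together with (1), this gives, for every integer $b\ge0$,
$$\Big|\int\rho\,(T^s-d^{-sb}\omega_b^s)\Big|\le Cd^{-sb}\int\rho\,\beta\wedge B_b^{s-1}.\tag{14}$$

**Lemma 8.** *There are constants $C,N_*$ with the following property. Given $N$, if $t$ is small enough, every $(n,t)$-admissible $\rho$ satisfies*
$$\int\rho\,B_{j_1}\wedge\dots\wedge B_{j_s}\le Cd^{j_1+\dots+j_s}\qquad(n\le j_i\le n+N).$$
*If $N\ge N_*$, it also satisfies $\int\rho B_{n+N}^s\le\frac\Gamma2d^{s(n+N)}$.*

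*Proof.* Write each factor as in (12). We claim that deleting all the terms $dd^cv$ changes the integral by $O_N(t)d^{sn}$. We use induction on the number of these terms.

With no such term, the integral is $O_N(d^{sn})$, by admissibility and $d^nT\le B_n$. By (13), deleting one term costs $O_N(t)$ times the integral with that factor replaced by $B_n$. This last integral is $O_N(d^{sn})$ by induction. The claim follows.

After the deletions, the first integral is at most $\Gamma d^{sn}\prod(1+c_{j_i-n})$. The second is at most
$$d^{sn}\big(c_N^s+\Gamma((1+c_N)^s-c_N^s)\big)\le d^{s(n+N)}(\Gamma/4+Cd^{-N}).\qquad∎$$

**Lemma 9.** *Let $\varphi$ be continuous on $\mathbb P^k$, with $\nu(\varphi)<0$ and $\varphi<0$ outside $U$. There is $\eta>0$ such that, for each large $N$ and all sufficiently small $t$, every $(n,t)$-admissible $\rho$ satisfies*
$$\mathbf E_\rho\sum_{j=n}^{n+N-1}\varphi(x_j)\le-\eta N.$$

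*Proof.* By Lemma 5, there is $\eta>0$ with $\int\varphi\,S\wedge T^s\le-3\eta$ for every invariant $S\in\mathcal C(\mathbb P^k)$. Limits of longer and longer Cesàro means are invariant. So, for large $N$,
$$\int\sum_{j<N}\varphi\circ f^j\ S\wedge T^s\le-2\eta N\qquad\text{for all }S\in\mathcal C(\mathbb P^k).$$
It suffices to show that, along any sequence of data and admissible weights with $t\to0$, every limit of $(x_n)_*\mathbf P_\rho$ has the form $S\wedge T^s$.

Put $S_\rho=d^{-sn}(x_n)_*(\rho[X])$. It is positive, and its mass is $1+O(t)$ by (14). Stokes' theorem gives
$$\int\rho^{-1}\mathrm d\rho\wedge d^c\rho\wedge\omega_n^{s-1}=-\int\rho\,dd^c\log\rho\wedge\omega_n^{s-1}\le t\Gamma d^{sn}.$$
By Cauchy–Schwarz, $\|\mathrm dS_\rho\|\le C\sqrt t$. Hence a subsequence of $S_\rho$ converges to some $S\in\mathcal C(\mathbb P^k)$.

Let $\psi>0$ be smooth on $\mathbb P^k$. Apply (14) to the weight $\rho\,\psi(x_n)$, with $\beta=C_\psi B_n$ and $b=n+m$. By Lemma 8, for $t$ small in terms of $m$,
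$$\big|\mathbf E_\rho\psi(x_n)-\langle S_\rho,\psi\,d^{-sm}(f^m)^*\omega^s\rangle\big|\le C_\psi d^{-m}.$$
Pass to the limit and then let $m\to\infty$, using (2). The limit measure is $S\wedge T^s$. ∎

**Lemma 10.** *There is a constant $C_1$ with the following property. Given $N,m\ge1$, if $t$ is small enough, every $(n,t)$-admissible $\rho$ satisfies*
$$\mathbf P_\rho\big(\Omega_{a+m}\ge d^{m/2}\Omega_a\big)\ge1-C_1/m\qquad(n\le a\le n+N).$$

*Proof.* Put $b=a+m$, $\Omega'=\Omega_b+d^m\Omega_a$, and $y=\log(\Omega'^s/\Omega_b^s)$. Then $0\le y\le Cm$. Where $\Omega_b\ge d^{m/2}\Omega_a$ fails, we have $y\ge\frac m2\log d$. So it suffices to prove $\mathbf E_\rho y\le C$, with $C$ independent of $N$ and $m$.

Since $\widehat{\Omega'}\ge0$, we have $dd^cy\ge-B_b-(s+1)d^mB_a$. Put $\rho'=\rho e^{y/m}$, so that $\rho\le\rho'\le C\rho$. Apply (14) to $\rho$ and to $\rho'$, and use Lemma 8:
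$$\frac1m\mathbf E_\rho y\le\int(\rho'-\rho)T^s\le d^{-sb}\int(\rho'-\rho)\omega_b^s+C\Big(t+\frac1m\Big).$$
Now $e^{y/m}-1\le e^y/m$ and $\omega_b\le\Omega_b$. Hence the first term on the right is at most $\frac1md^{-sb}\int\rho\,\Omega'^s$, which is at most $C/m$ by Lemma 8. Take $t\le1/m$. ∎

### 5.3 Proof of Proposition 7

We define functions $Y_n$ on $X$, and first prove the following drift estimate. For some $N\ge N_*$ and $t_0>0$,
$$\mathbf E_\rho(Y_{n+N}-Y_n)\le-1\quad\text{for every }(n,t_0)\text{-admissible }\rho.\tag{15}$$

*Drift for (a).* Choose a smooth $\varphi$ as in Lemma 9, with $\varphi\ge\psi-\nu(\psi)-\varepsilon$ on $K$. Put $Y_n=\sum_{j<n}\varphi(x_j)$. Lemma 9 gives (15).

*Drift for (b).* We may assume $\varepsilon<\ell_s$. Choose a smooth $\varphi$ equal to $2\ell_s-\varepsilon$ on $K$ and to $-1$ outside $U$. Put
$$Y_n=\sum_{j<n}(\varphi(x_j)-u_j),\qquad b=2\ell_s-\varepsilon/2.$$
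For $m,l\ge2$, let $O$ be the set of $x\in\mathbb P^k$ with the following property: on every complex $s$-plane of $T_x\mathbb P^k$ on which $H_m\ge d^{m/2}\omega$, we have $H_l^s>e^{bl}H_m^s$. This set is open, by compactness of the Grassmannian.

We use the Oseledets theorem for noninvertible cocycles [R]. At $\nu$-almost every $x$ there is a subspace $E(x)$ of codimension $s$ whose vectors have nonpositive exponents. Moreover, $\frac1l\log\|\wedge^sDf^l|_V\|\to\ell_s$, uniformly on compact sets of $s$-planes $V$ transverse to $E(x)$.

For large $m$ we have $H_m<d^{m/2}\omega$ on $E(x)$. The planes in the definition of $O$ then form a compact set of planes transverse to $E(x)$. Hence $\nu(O)$ is arbitrarily close to 1 if $m$, and then $l$, are large.

We can therefore fix $m,l$ and a continuous function $0\le\zeta\le\mathbf 1_O$ such that
$$\varphi'=\varphi-b(\zeta-C_1/m)$$
satisfies the hypotheses of Lemma 9.

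Suppose that $x_a\in O$ and $\Omega_{a+m}\ge d^{m/2}\Omega_a$ at a point of $X$. There
$$x_a^*H_m=\Omega_{a+m}-\Omega_a+\omega_a$$
dominates both $\Omega_a$ and $d^{m/2}\omega_a$. So $x_a$ is immersive at that point, and
$$\Omega_{a+l}^s\ge x_a^*H_l^s\ge e^{bl}x_a^*H_m^s\ge e^{bl}\Omega_a^s.$$
Since $u_j\ge0$ everywhere, Lemma 10 gives
$$\frac1l\,\mathbf E_\rho(u_a+\dots+u_{a+l-1})\ge b\big(\mathbf E_\rho\zeta(x_a)-C_1/m\big).$$
Sum over $n\le a<n+N$ and use Lemma 9:
$$\mathbf E_\rho(Y_{n+N}-Y_n)\le\mathbf E_\rho\sum_{j=n}^{n+N-1}\varphi'(x_j)+Cl\le-\eta N+Cl.$$
This proves (15) for large $N$.

*Iteration.* We have $dd^c\sum_{j<n}u_j=dd^c\log(\Omega_n^s/\Omega_0^s)\le\widehat\Omega_n$. Thus, in both cases,
$$dd^cY_n\ge-CB_n,\qquad|Y_{n+N}-Y_n|\le CN.$$
Decrease $t_0$ so that Lemma 8 applies. Put $\rho_n=e^{tY_n}$, with $t>0$ so small that $dd^c\log\rho_n\ge-t_0B_n$ and $2^{-1/2}\le\rho_{n+N}/\rho_n\le2^{1/2}$.

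By the second part of Lemma 8 and induction, $\rho_n$ is $(n,t_0)$-admissible whenever $N$ divides $n$. For such $n$, (15) gives
$$\int\rho_{n+N}T^s\le(1-t+C_Nt^2)\int\rho_nT^s.$$
For small $t$ it follows that $\int\rho_n\,\mathrm d\mathbf P\le Ce^{-cn}$. Admissibility and $\omega_n\le B_n$ give the same bound for $\mathbf P_n$. Both bounds extend to all $n$, because $\rho_{n+1}\le C\rho_n$ and $\omega_{n+1}\le C\omega_n$.

Finally, if $x_0\in U'$, then $x_j\in K$ for $j\ge2$. So failure of (a) or (b) implies $Y_n\ge-C$. Markov's inequality completes the proof. ∎

**Corollary 11.** *Let $\kappa>\chi_{s+1}$ be real. Typically,*
$$\|\wedge^{s+1}Df^n(x_0)\|^2\,\omega_0^s\le e^{2\kappa n}\,\omega_n^s,\tag{16}$$
$$\Omega_n\ge d^{n/2}\Omega_0\quad\text{and}\quad\mu_{s+1}(n,x_0)\le d^{n/4}.\tag{17}$$

*Proof.* By (9) and Proposition 7(a), a subadditive sequence typically satisfies $F_n(x_0)\le bn$ whenever $b$ exceeds its rate.

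Since $\int\Omega_n^s\le C(\delta d^n)^s$, the inequality $\omega_n^s\ge e^{-\varepsilon n}\Omega_n^s$ fails on a set of $\mathbf P_n$-measure at most $Ce^{-\varepsilon n}$. Combine this with Proposition 7(b) and the upper bound for $\|\wedge^{s+1}Df^n\|$. For small $\varepsilon$ this proves (16) with respect to $\mathbf P_n$. **We assert and use (16) only for $\mathbf P_n$.**

We prove (17) for both measures. By $(*)$, the least eigenvalue of $\Omega_n$ relative to $\Omega_0$ is at least $(\Omega_n^s/\Omega_0^s)/\Pi_n^{s-1}$. Typically this is at least $e^{n(2\chi_s-2\varepsilon)}\ge d^{n/2}$. Again by $(*)$,
$$\mu_{s+1}=\Pi_n^{s+1}/\Pi_n^s\le\Pi_n^{s+1}\,\Omega_0^s/\Omega_n^s.$$
Typically this is at most $e^{2\varepsilon n}\le d^{n/4}$. ∎

The next lemma shows that $u_n$ almost forgets the tangent plane and the initial metric. On $\mathbb P^k$ put
$$Q_n=H_n^s\wedge\omega^p/\omega^k,\qquad\psi_n=\log(Q_{n+1}/Q_n).$$
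Then $\max(1,J_n^s)\le Q_n\le\Pi_n^s$, $0\le\psi_n\le C$, and $\|\psi_n\|_{\mathcal C^2}\le C^{n+1}$.

**Lemma 12.** *We have $\int|\psi_{j+m}-\psi_m\circ f^j|\,\mathrm d\sigma\le Ce^{-cm}$ for all $j,m\ge0$.*

*Proof.* We first show, for any datum and $n\ge2$, that (17) implies
$$|u_n-\psi_n(x_0)|\le Cd^{-n/8}.\tag{18}$$
For $i=n,n+1$ we have $0\le\Omega_i-\gamma^*H_i\le\Omega_0\le d^{-n/2}\Omega_n$. So $\gamma$ is immersive at the point considered. Its tangent plane $V$ satisfies
$$e^{u_n}=(H_{n+1}^s/H_n^s)|_V+O(d^{-n/2}),\qquad H_n\ge d^{n/2}\omega\ \text{ on }V.$$
In particular $\mu_s\ge d^{n/2}$.

Take an $H_n$-orthonormal basis in which $\omega=\operatorname{diag}(1/\mu_i)$. Let $V_*$ be the span of its first $s$ vectors. An $H_n$-unit vector $v\in V$ satisfies
$$\sum_{i>s}|v_i|^2\le\mu_{s+1}d^{-n/2}\le d^{-n/4}.$$
So the $H_n$-angle between $V$ and $V_*$ is $O(d^{-n/8})$. Since $H_n\le H_{n+1}\le CH_n$, the values of $H_{n+1}^s/H_n^s$ on these two planes differ by $O(d^{-n/8})$.

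On the other hand, $Q_{n+1}/Q_n$ is a weighted mean of the principal $s\times s$ minors of $H_{n+1}$. The minor indexed by $I$ has weight $\prod_{i\in I}\mu_i$. All minors other than that of $V_*$ have relative weight $O(\mu_{s+1}/\mu_s)=O(d^{-n/4})$. This proves (18).

Now let $L\subset\mathbb P^k$ be a linear subspace of dimension $s$. Consider the datum $(f^j|_L,H_j|_L)$ at time $m$, and the datum $(\mathrm{id}|_L,\omega|_L)$ at time $j+m$. They have the same function $u$ and the same measure $\mathbf P=[L]\wedge T^s$. By (17) and (18),
$$\int_U|\psi_{j+m}-\psi_m\circ f^j|\ [L]\wedge T^s\le Ce^{-cm}.$$
Average over $L$, using Crofton's formula $\int[L]\,\mathrm dL=\omega^p$. Since $\sigma\le C\mathbf 1_U\,\omega^p\wedge T^s$, the lemma follows. ∎

## 6. Hyperbolicity and exponential speed

We now replace the crude bound used in Proposition 4 by one governed by $\chi_{s+1}$.

**Lemma 13.** *For each real $\kappa>\chi_{s+1}$ there are $C,c>0$ such that*
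$$|\langle\tau^r-\tau,\phi_n\rangle|\le C(re^{\kappa n}+e^{-cn})\qquad(\phi\in\mathcal P_1,\ 0<r\le r_0).$$

*Proof.* It suffices to prove this for $S=\Lambda^mR$ in place of $\tau$, uniformly in $m\ge1$.

Every positive current is represented by a positive measure $\mathbf v$ on the bundle of complex tangent $s$-planes, through $\phi\mapsto\int(\phi/\omega^s)|_V\,\mathrm d\mathbf v(V)$. To represent its push-forward by a holomorphic map $g$, multiply $\mathbf v$ by $\|\wedge^sDg|_V\|^2$ and take the image under $Dg$.

The automorphism group acts transitively on this bundle. So regularizing a measure that represents $\tau$ gives a measure with bounded density that represents $R$. This measure is dominated by a constant times the average of the measures representing the linear subspaces $[L]$. Push it forward by $g_Z\circ f^m$ and multiply by $d^{-sm}$. For $|Z|\le r_0$, we get a measure $\mathbf v_Z$ over $U$ representing $(g_Z)_*S$.

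Let $\mathbf Q_Z$ be the probability measure $d^{-sn}\|\wedge^sDf^n|_V\|^2\,\mathbf v_Z$. Let $w(V)$ be the norm of the map
$$T_x\mathbb P^k/V\longrightarrow T_{f^n(x)}\mathbb P^k/Df^n(V)$$
induced by $Df^n$. Then $w(V)\le\|\wedge^{s+1}Df^n(x)\|/\|\wedge^sDf^n|_V\|$.

Consider the data $\gamma=g_Z\circ f^m|_L$, with $\Omega_0=\gamma^*\omega+\omega|_L$. The measure $\mathbf Q_Z$ is dominated by a constant times the average of the images of their measures $\mathbf P_n$. Hence (16) gives
$$\mathbf Q_Z(w>e^{\kappa n})\le Ce^{-cn}.$$

Put $h_\phi(Z)=\langle(g_Z)_*S,\phi_n\rangle$, and define $h_\Phi$ in the same way. Formula (4) gives
$$|\nabla h_\phi(Z)|\le C\int w\,\mathrm d\mathbf Q_Z,\qquad\int w^2\,\mathrm d\mathbf Q_Z\le C\Delta h_\Phi(Z).$$
For the first inequality, note that the restriction of $\iota_\xi\partial\phi_n$ to $V$ depends on $Df^n\xi$ only modulo $Df^n(V)$. For the second, use $dd^c\Phi=\omega^{s+1}$ on $U$ and the fact that holomorphic vector fields span every tangent space.

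Since $|h_\Phi|\le C$, integration by parts gives
$$\int(\Delta h_\Phi)(rZ)\,\vartheta(Z)\,\mathrm dZ=r^{-2}\int h_\Phi(rZ)\,\Delta\vartheta(Z)\,\mathrm dZ\le Cr^{-2}.$$
Applying Cauchy–Schwarz on the set $\{w>e^{\kappa n}\}$, we obtain
$$\Big|\frac{\mathrm d}{\mathrm dr}\langle S^r,\phi_n\rangle\Big|\le C\big(e^{\kappa n}+e^{-cn}/r\big).$$
This derivative is also bounded by $C^{n+1}$. Use the latter bound for radii below $(eC)^{-n}$ and the former for larger radii. Integration gives the bound $C(re^{\kappa n}+ne^{-cn}+e^{-n})$. ∎

Combining Lemma 13 with (5) for $S=\tau$ gives, uniformly in $\phi\in\mathcal P_1$,
$$a_n\le C_0|\log r|\,(a_n-a_{n+N_0})+C(re^{\kappa n}+e^{-cn}).\tag{19}$$
Here $C$ and $c$ depend on $\kappa$, but $C_0$ and $N_0$ do not.

### Proof of Theorem 1, parts 1 and 2

*Step 1: superpolynomial decay.* Since $\chi_{s+1}\le0$, we may take any $\kappa>0$ and $r=e^{-2\kappa n}$ in (19). For large $n$,
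$$a_{n+N_0}\le\Big(1-\frac1{2C_0\kappa n}\Big)a_n+Ce^{-cn}.$$
Thus $a_n=O(n^{-1/(2C_0N_0\kappa)})$. Since $\kappa$ is arbitrary, (6) shows that $D_n$ decays faster than every power of $n$.

*Step 2: hyperbolicity.* Put $b_n=\int\psi_n\,\mathrm d\sigma$. Lemma 12 and (8) give
$$|b_{j+m}-\nu(\psi_m)|\le Ce^{-cm}+C^{m+1}D_j^{\,c}.$$
Take $m=\lceil(3/c)\log n\rceil$, and use this with $j=n-m$ and with $j=n+1-m$. By Step 1, $|b_{n+1}-b_n|=O(n^{-3})$. So $b_n=b+O(n^{-2})$ for some $b$. Summing gives
$$\int\log Q_n\,\mathrm d\sigma=nb+O(1).$$
Since $Q_n\le\Pi_n^s$ and $\log\Pi_n^s$ has rate at most $2\ell_s$, we have $b\le2\ell_s$. Since $J_n^s\le Q_n$, inequality (10) now yields
$$2n\chi_{s+1}\le\log D_n+C.$$
The right side is negative for large $n$, so $\chi_{s+1}<0$. Together with Lemma 6, this proves part 2.

*Step 3: exponential decay.* We may now take $\kappa<0$ and $r=r_0$ in (19). This gives $a_{n+N_0}\le\theta a_n+Ce^{-cn}$ for some $\theta<1$. By (6), $D_n\le C\lambda^n$ for some $\lambda<1$. This is part 1 for $\alpha=2$. Interpolation with the uniform mass bound gives the other values of $\alpha$. ∎

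## 7. Volume growth and mixing

In this section we increase $\lambda<1$ when necessary.

### Proof of part 3

Fix $\chi_{s+1}<\kappa<0$. Apply (16) to the inclusions of linear subspaces and average over them. We find that $J_n^{s+1}\le Ce^{2\kappa n}J_n^s$ on $U'\setminus E_n$, where
$$d^{-sn}\int_{E_n}J_n^s\,\omega^k\le Ce^{-cn}.$$
Let $0\le\zeta\le1$ be smooth, compactly supported in $U'$, and equal to 1 on $U$. For $n\ge1$, integration by parts gives
$$v_n:=d^{-sn}\int\zeta^2J_n^{s+1}\omega^k=\int\zeta^2dd^c\Phi_n\wedge\omega^{p-1}\le Cd^{-sn}\int\zeta\,(J_n^sJ_n^{s+1})^{1/2}\omega^k.$$
Using Cauchy–Schwarz on $E_n$, we get $v_n\le Ce^{\kappa n}+Ce^{-cn}v_n^{1/2}$. Hence $v_n$ decays exponentially. ∎

### Proof of part 4

Let $\mathcal A$ be the set of real currents $S$ of bidimension $(s,s)$ such that:

- $-S'\le S\le S'$ for some $S'\in\mathcal C(\overline U)$;
- $\|\mathrm d\Lambda^mS\|\le d^{-m/2}$ for all $m\ge0$.

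Put $\pi S=S-\langle S,\omega^s\rangle\tau$ and $\epsilon_n=\sup_{S\in\mathcal A}\|\pi\Lambda^nS\|_{-2}$. We show that $\epsilon_n$ decays exponentially.

First, $\epsilon_n\to0$. Indeed, consider a limit of $\Lambda^{n_i}S_i$, with $S_i\in\mathcal A$ and $n_i\to\infty$. For every $n$ it can be written $\Lambda^nS$ with $S\in\mathcal A$ closed. Part 1, applied to $S'+S$ and $S'$, shows that it is a multiple of $\tau$.

Next let $S\in\mathcal A$, $m\ge1$ and $\phi\in\mathcal P_1$. By (4), the functions
$$Z\mapsto\langle(g_Z)_*\Lambda^m(S'\pm S),\phi_n\rangle+C^{n+1}d^{-m/2}|Z|^2$$
are psh. The submean inequality and part 1 give
$$|\langle(\Lambda^mS)^{r_0}-\Lambda^mS,\phi_n\rangle|\le C\lambda^n+C^{n+1}d^{-m/2}.\tag{20}$$
The same bound holds with $\tau$ in place of $\Lambda^mS$.

Choose $S_*\in\mathcal C(K)$ whose support contains the supports of all currents in $\mathcal C(K)$. A convex combination of a dense sequence has this property. The form $(\pi\Lambda^mS)^{r_0}$ has $\mathcal C^1$ norm at most $C\epsilon_m$. It is supported in a fixed compact set on which $S_*^{2r_0}$ is strictly positive. Hence it belongs to $C\epsilon_m\mathcal A$. Since $\pi\Lambda^n\pi=\pi\Lambda^n$, estimate (20) yields
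$$\epsilon_{n+m}\le C_2\epsilon_n\epsilon_m+C\lambda^n+C^{n+1}d^{-m/2}.$$

Take $n=\lfloor\theta N\rfloor$ and $m=N-n$, with $\theta>0$ small. Then $z_N=C_2\epsilon_N$ satisfies $z_N\le z_nz_m+Ce^{-2cN}$. Choose $N_1$ such that $z_N\le\frac14$ and $Ce^{-cN}\le\frac14$ for $N\ge N_1$. Choose $0<c'\le c$ such that
$$z_N\le\tfrac12e^{-c'N}$$
for $N_1\le N\le(N_1+1)/\theta$. By induction, this holds for all $N\ge N_1$.

Finally, assume $\|\varphi_i\|_{\mathcal C^2}\le1$. Put $u=\prod_{i<j}\varphi_i\circ f^{n_i}$ and $N=n_j-n_{j-1}$. The forms $\pm dd^cu$ and $\mathrm du\wedge d^cu$ are bounded by $C_j\sum_{i<j}\omega_{n_i}$. By (3), $S=\Lambda^{n_{j-1}}(u\tau)$ belongs to $C_j\mathcal A$.

Put $\psi=\varphi_j-\nu(\varphi_j)$. Two applications of (2) give, for every $m$,
$$\int u\cdot\psi\circ f^{n_j}\,\mathrm d\nu=\langle\Lambda^NS,\psi\,d^{-sm}\omega_m^s\rangle+O_j(d^{-m})=O_j(d^{-m}+C^m\epsilon_N).$$
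Take $m$ to be a small multiple of $N$. The right side is then exponentially small, at a rate independent of $j$. Induction on $j$ proves part 4. ∎
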